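\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,vlined,ruled]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ex}{ex}
\newcommand{\eps}{\varepsilon}

\title{Near-Optimal $k$-Arc-Connected Networks from Light Optimal Faces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Karger showed that a cheapest $k$-edge-connected spanning multi-subgraph of an undirected $n$-vertex graph can be approximated within $1+O(\sqrt{\log n/k})$. His sampling argument fails in directed graphs. There, for general costs, no ratio tending to $1$ was known unless $k$ grows faster than $n$, and the standard guarantee is a factor of $2$ from 1981.

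We obtain the ratio $1+O(\sqrt{\log^5 n/k})$ in directed graphs, relative to the cut relaxation. Our algorithm loosely parallels the principle of Linhares and Swamy, generalized by Swamy, Traub, Vargas Koch, and Zenklusen, of first optimizing and then rounding within the optimal face. We choose the objective at random so that the optimal face is light, meaning that all arcs it uses are cheap even when bought in full. Rounding up then suffices.
\end{abstract}

\section{Introduction}\label{sec:intro}

Designing a cheap network that survives link failures is a central task of combinatorial optimization. In undirected graphs, this task becomes easier to approximate as the required connectivity grows, provided that links can be bought more than once. We show that the same happens in directed graphs.

Let $G=(V,A)$ be a strongly connected digraph with $n\ge 2$ vertices and costs $c\in\mathbb{Q}^A_{\ge0}$. A vector $x\in\mathbb{R}^A_{\ge0}$ is \emph{$k$-arc-connected} if
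\[
x(\delta^-(S))\ge k\qquad\text{for all }\emptyset\ne S\subsetneq V,
\]
where $\delta^-(S)$ is the set of arcs entering $S$. Given $k\in\mathbb{Z}_{\ge1}$, the \emph{$k$-arc-connected spanning multi-subgraph problem} ($k$-ACSM) asks for an integral $k$-arc-connected vector $z$ minimizing $c^Tz$. Let $Q_G$ be the polyhedron of $1$-arc-connected vectors, and let
\[
L:=\min\{c^Tx : x\in Q_G\}.
\]
The cut relaxation of $k$-ACSM has value $kL$. The undirected counterpart of the problem is called $k$-ECSM.

\begin{theorem}[Karger \cite{Kar99}]\label{thm:karger}
For $k\ge\log n$, there is a randomized polynomial-time $(1+O(\sqrt{\log n/k}))$-approximation for $k$-ECSM.
\end{theorem}

Much less is known for $k$-ACSM. Following Frederickson and J\'aJ\'a~\cite{FJ81}, one can take $k$ copies of a cheapest out-arborescence and of a cheapest in-arborescence with the same root. This costs at most $2kL$. Alternatively, one can round up an optimal extreme point in the metric closure. It has $O(n)$ arcs in its support~\cite{GGTW09}, each of cost at most $L$, so the ratio is $1+O(n/k)$. To our knowledge, no ratio tending to $1$ was known for general costs and any $k=O(n)$.

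Karger rounds the edges independently, and a small example shows why this fails in digraphs. Join $u$ to $v$ by $2k$ long, internally disjoint paths whose arcs have value $1/2$. Add arcs of value $k$ from $v$ to all other vertices and from all other vertices to $u$. This vector is $k$-arc-connected. Yet independent rounding is likely to break every one of the paths, after which $v$ cannot be reached from $u$. This leaves the following question.

\begin{question}\label{q:main}
Does Theorem~\ref{thm:karger} have a directed counterpart? That is, for fixed $\eps>0$, does $k$-ACSM admit a $(1+\eps)$-approximation once $k$ exceeds some polylogarithmic function of $n$?
\end{question}

Our main result answers it affirmatively.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, in expected polynomial time, computes an integral $k$-arc-connected vector $z$ with
\[
c^Tz\le\Bigl(1+O\Bigl(\sqrt{\tfrac{\log^5n}{k}}\Bigr)\Bigr)\,kL .
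\]
\end{theorem}

In particular, the same factor bounds the integrality gap of the cut relaxation. We do not know whether the dependence on $n$ can be removed, as it can in undirected graphs. Our proof also needs that arcs may be bought repeatedly.

Theorem~\ref{thm:main} follows from a structural statement that does not involve $k$. We write $c(F):=\sum_{a\in F}c(a)$ for an arc set $F$.

\begin{theorem}\label{thm:light}
Given $\eps\in(0,1]$, one can compute in expected polynomial time a point $x\in Q_G$ with
\begin{itemize}
\item $c^Tx\le(1+\eps)L$, and
\item $c(\supp x)=O(\eps^{-1}\log^5n)\cdot L$.
\end{itemize}
\end{theorem}

Our algorithm shares its two-step outline with the technique of Linhares and Swamy~\cite{LS18}, in the general form given by Swamy, Traub, Vargas Koch, and Zenklusen~\cite{STVZ25}. There, one first optimizes over a relaxed region and then rounds without leaving the minimal face containing the optimum. The saving of the first step pays for the error of the second. Their theorem needs a rounding algorithm with small error on every face, and we know of none for directed cuts. Instead, we use the first step to select a face on which the simplest rounding has small error. The outcome can again be stated as rounding without loss in cost.

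\begin{corollary}\label{cor:preserve}
There is a constant $\gamma$ such that the following holds. Let $x\in\mathbb{R}^A_{\ge0}$ be $k$-arc-connected, and let $k':=\lfloor k-\gamma\sqrt{k\log^5n}\rfloor$.
\begin{itemize}
\item An integral $k'$-arc-connected vector $z$ with $c^Tz\le c^Tx$ can be computed in expected polynomial time.
\item The vector $x$ dominates a convex combination of integral $k'$-arc-connected vectors.
\end{itemize}
\end{corollary}

\subsection{Further related work}

Pritchard~\cite{Pri10} conjectured that $k$-ECSM has a $(1+O(1/k))$-approximation. Karlin, Klein, Oveis Gharan, and Zhang~\cite{KKOZ22} obtained $1+O(1/\sqrt k)$, and Hershkowitz, Klein, and Zenklusen~\cite{HKZ24} proved the conjecture. See Kumar and Swamy~\cite{KS25} and Fu, Klein, and Koh~\cite{FKK26} for sharper bounds. All of these results concern undirected graphs. For digraphs with unit costs, Gabow, Goemans, Tardos, and Williamson~\cite{GGTW09} obtained the ratio $1+2/k$ by rounding up an extreme point. Blauth and Zenklusen~\cite{BZ26} recently gave another extension of face-preserving rounding and applied it to thin trees.

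Several tools in our proof come from elsewhere. Lemma~\ref{lem:tidy} adapts a property of tight sets used for the asymmetric traveling salesman problem~\cite{STV20,TV22}. Breaking ties with random costs goes back to the isolation lemma~\cite{MVV87}. Memoryless perturbations are used to control near-ties in low-diameter decompositions~\cite{LiS93,MPX13}. Hitting long paths with a random sample is a standard device~\cite{UY91}, and our union bound over short descriptions is an Occam argument as in~\cite{BEHW87}.

\subsection{Organization of the paper}

Section~\ref{sec:approach} presents and analyzes the algorithm for finding a light face. Section~\ref{sec:applications} derives Theorem~\ref{thm:light}, Theorem~\ref{thm:main}, and Corollary~\ref{cor:preserve} from it.

\section{Our approach}\label{sec:approach}

Throughout this section, $K$ is the complete digraph on $V$, logarithms are to base $2$, the number $n$ exceeds a sufficiently large absolute constant, and $n^{-2}\le\eps\le1$. The arcs of $K$ have lengths $\ell$ that satisfy the triangle inequality and
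\begin{equation}\label{eq:range}
1\le\ell(a)\le2n^4\ \text{ for all arcs }a,\qquad \Lambda:=\min\{\ell^Tx:x\in Q_K\}\le2n^4 .
\end{equation}
Section~\ref{sec:applications} reduces the general case to this one. The \emph{class} of an arc is $\cl(a):=\lfloor\log\ell(a)\rfloor$. It lies in $\{0,\dots,h-1\}$, where $h:=\lfloor\log(2n^4)\rfloor+1$.

We turn lengths into prices by granting two discounts. The first makes a shortcut cheaper than the walk it replaces. The second is random and much smaller. Let $C$ be the absolute constant fixed after Definition~\ref{def:sketch}, let $J$ be the least integer with $2^J\ge16C\log n$, and set
\[
s:=\lceil3\log n\rceil,\qquad \alpha:=\frac{\eps}{4h},\qquad \beta:=\frac{\alpha}{2^{J+1}s}.
\]
Thus $1/\beta=O(\eps^{-1}\log^3n)$, and $1/\beta\le n^3$ because $n$ is large.

Let $g$ be the continuous function with $g(0)=0$ whose slope is $1$ on $[0,1]$, is $1-(j+1)\alpha$ on $[2^j,2^{j+1}]$ for $0\le j<h$, and is $1-h\alpha$ beyond $2^h$. It is concave and increasing, and $(1-\eps/4)t\le g(t)\le t$. By concavity, $g(t)+g(t')-g(t+t')$ is nondecreasing in both arguments. Hence, for $0\le j<h$ and $t,t'\ge2^j$,
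\begin{equation}\label{eq:reward}
g(t)+g(t')-g(t+t')\ \ge\ 2g(2^j)-g(2^{j+1})\ \ge\ \alpha2^j .
\end{equation}

\begin{algorithm}[ht]
\caption{Finding a light optimal face.}\label{alg:main}
For each arc $a$, independently draw $\sigma_a\in\mathbb{Z}_{\ge0}$ with $\Pr[\sigma_a=j]=2^{-j-1}$.

Set $p(a):=g(\ell(a))-\beta\,2^{\cl(a)}\sigma_a$ for each arc $a$. Abort if some $\sigma_a$ exceeds $s$.

\Return an optimal solution $x^*$ of $\min\{p^Tx:x\in Q_K\}$.
\end{algorithm}

\begin{theorem}\label{thm:guarantee}
With probability at least $1/2$, Algorithm~\ref{alg:main} returns a point $x^*\in Q_K$ with
\begin{itemize}
\item $\ell^Tx^*\le(1+\eps)\Lambda$, and
\item $\ell(\supp x^*)=O(\eps^{-1}\log^5n)\cdot\Lambda$.
\end{itemize}
\end{theorem}

The algorithm aborts with probability at most $n^22^{-s-1}\le1/4$. Whenever we refer to $x^*$, we assume that it did not abort. Since $\beta s\le\eps/4$, we then have
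\begin{equation}\label{eq:prices}
(1-\eps/2)\,\ell(a)\le p(a)\le\ell(a)\qquad\text{for all arcs }a.
\end{equation}

Let $F:=\supp x^*$, and let $y=(y_S)$ be an optimal dual solution. Two sets $S,S'$ \emph{cross} if $S\cap S'$, $S\setminus S'$, $S'\setminus S$, and $V\setminus(S\cup S')$ are all nonempty. By standard uncrossing, we may assume that the support $\mathcal{C}$ of $y$ is \emph{cross-free}, so no two of its members cross. (Take an optimal $y$ minimizing $\sum_Sy_S|S||V\setminus S|$.) Define
\[
Y:=\sum_{S\in\mathcal{C}}y_S,\qquad d(u,v):=\sum_{S\in\mathcal{C}:\ u\notin S,\ v\in S}y_S .
\]
The function $d$ satisfies the triangle inequality, and $Y=p^Tx^*\le\Lambda$. Dual feasibility and complementary slackness give
\begin{equation}\label{eq:cs}
d\le p\text{ on all arcs},\qquad d=p\text{ on }F,\qquad x^*(\delta^-(S))=1\text{ for }S\in\mathcal{C}.
\end{equation}

These relations give an analogue of the principle of~\cite{LS18,STVZ25} in our setting. Every vector $z$ supported on $F$ has price $\sum_Sy_S\,z(\delta^-(S))$, while every $k$-arc-connected vector has price at least $kY$. So a rounding that preserves the face only needs small error on the cuts in $\mathcal{C}$, and only on average. For $z=\lceil k'x^*\rceil$, this average error is at most $p(F)/Y$. A slack of $k-k'\ge p(F)/Y$ therefore pays for the rounding, and our task is to bound $p(F)$.

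To do so, we show that the values of $d$ on a small set of \emph{hubs} nearly determine the prices of many arcs in $F$. Random prices cannot be predicted from so little information, and hence $F$ has few arcs in each class.

\subsection{Finding hubs}

For a walk $W$ from $w$ to $w'$, let $d(W)$ be the sum of $d$ over its arcs, counted with multiplicity. Its \emph{excess} is $\ex(W):=d(W)-d(w,w')$. By the triangle inequality, a subwalk has no larger excess than the whole walk.

We use the tree representation of cross-free families~\cite{EG77}. It consists of a tree $T$ and a map from $V$ to the nodes of $T$. The edges of $T$ correspond bijectively to the bipartitions $\{S,V\setminus S\}$ with $S\in\mathcal{C}$, and deleting an edge splits $V$ into the two parts of its bipartition. We call these parts the \emph{shores} of the edge and give the edge the weight $y_S+y_{V\setminus S}$. The total weight of $T$ is $Y$. The shores contained in any fixed shore form a laminar family.

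An \emph{entry} of a shore $B$ is the head of an arc of $F$ entering $B$. An \emph{exit} is the tail of an arc of $F$ leaving $B$. Every shore has both. A walk inside $B$ is \emph{tidy} if, for every shore $B'\subseteq B$, its visits to vertices of $B'$ are consecutive.

\begin{lemma}\label{lem:tidy}
Let $B$ be a shore with an entry $v$ and an exit $v'$. Then $F$ contains a tidy $v$-$v'$ walk inside $B$.
\end{lemma}

\begin{proof}
We first find some $v$-$v'$ walk in $F$ inside $B$. Suppose that $B\in\mathcal{C}$, and let $R$ be the set of vertices that can reach $v'$ inside $B$. Every arc of $F$ entering $R$ enters $B$. As $x^*(\delta^-(R))\ge1=x^*(\delta^-(B))$, every arc of $F$ entering $B$ must enter $R$. Thus $v\in R$. If instead $V\setminus B\in\mathcal{C}$, apply the same argument to the set of vertices reachable from $v$ inside $B$ and to the arcs leaving it.

Now process the shores $B'\subsetneq B$ in order of nonincreasing size. If the current walk meets $B'$, then its first vertex in $B'$ is an entry of $B'$ and its last one is an exit. Replace the part between them by a walk inside $B'$, which exists by the first paragraph. A shore processed earlier either contains $B'$ or is disjoint from it. In both cases the visits to that shore remain consecutive.
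\end{proof}

\begin{lemma}\label{lem:hubs}
Let $r>0$, and let $F'\subseteq F$ be a nonempty set of arcs $a$ with $d(a)\ge3r$. There is a set $Z_0\subseteq V$ with $|Z_0|\le24Y/r$ such that at least half of the arcs of $F'$ lie on a walk in $F$ that has both ends in $Z_0$ and excess at most $10r$.
\end{lemma}

\begin{proof}
\emph{Marking edges.} An edge $f$ of $T$ has two \emph{branches}, each consisting of $f$ and one component of $T-f$. Call $f$ \emph{heavy} if both branches have weight at least $r$. The tree path between the ends of an arc of $F'$ has weight at least $3r$. Hence $Y\ge3r$, and there is a heavy edge. An edge between two heavy edges is heavy, so the heavy edges form a subtree, the \emph{skeleton}. For each non-heavy edge incident with the skeleton, we call its branch pointing away from the skeleton a \emph{hair}. Each hair has weight less than $r$, and the hairs partition the non-heavy edges.

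Each leaf of the skeleton gives a branch of weight at least $r$. These branches are edge-disjoint unless the skeleton is a single edge. So the skeleton has at most $Y/r$ leaves. Mark all skeleton edges incident with a node of skeleton degree at least $3$. There are at most $3Y/r$ of them, and the other skeleton edges form paths. Traverse each path, and mark an edge whenever the weight accumulated since the last mark reaches $r$. This marks at most $Y/r$ further edges. The unmarked skeleton edges now form maximal paths, which we call \emph{runs}. Each run has weight less than $r$, and its nodes have skeleton degree at most $2$.

Finally, for each hair independently, mark its first edge with probability equal to the weight of the hair divided by $r$. In this case we call the hair marked. A shore is marked if its edge is. For each marked shore, designate one entry and one exit, and let $Z_0$ consist of all designated vertices. The designated vertices, and the walks taken from Lemma~\ref{lem:tidy} below, are chosen by a fixed rule that does not depend on the random marks.

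\emph{Extending an arc.} Let $a=(u,v)\in F'$. Its tree path contains a marked skeleton edge, since otherwise it would lie within two hairs and one run and have weight less than $3r$. Fix such an edge, with shores $B^+\ni v$ and $B^-\ni u$.

Starting from $v_1:=v$, we build a walk $W^+$ in stages. In stage $j$, let $B_j$ be the smallest marked shore with $v_j\in B_j\subseteq B^+$. The vertex $v_j$ will be an entry of $B_j$; for $j=1$ this is witnessed by $a$. Follow a tidy walk inside $B_j$ from $v_j$ to the designated exit of $B_j$. If this walk meets a marked shore properly contained in $B_j$, stop at the first such vertex, call it $v_{j+1}$, and begin the next stage. Then $v_{j+1}$ is an entry of $B_{j+1}\subsetneq B_j$. Otherwise, $W^+$ ends at the designated exit, which is a vertex $w'\in Z_0$.

The walk $W^+$ is tidy inside $B^+$. Indeed, a shore $B'\subseteq B^+$ that is not contained in $B_1$ contains all of $W^+$ or none of it. For any other $B'$, let $j$ be largest with $B'\subseteq B_j$. The walk does not meet $B_j$ before $v_j$, and stage $j$ is tidy. Any later stages stay in $B_{j+1}$, which is contained in $B'$ or disjoint from it.

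\emph{Bounding the excess.} Call a shore $B'\subseteq B^+$ \emph{abandoned} if $W^+$ meets it but $w'\notin B'$. No marked shore is abandoned. We bound the total weight of the edges with an abandoned shore.

Suppose that $B'$ is an abandoned shore of a skeleton edge. Take a vertex of $W^+$ in $B'$. The smallest marked shore inside $B^+$ containing this vertex is some $B_j$. As $w'\in B_j\setminus B'$, we have $B'\subsetneq B_j$. Hence $B_j$ belongs to a skeleton edge, and the edge of $B'$ lies in the run that starts there. If $B_{j+1}$ also belonged to a skeleton edge, this edge would lie beyond the end of the run, giving $w'\in B_{j+1}\subseteq B'$. So $j$ is the last index for which $B_j$ belongs to a skeleton edge. Thus all skeleton edges with an abandoned shore lie in one run, and they weigh less than $r$ in total.

Next, consider the walk that we would obtain if no hair were marked, and list the hairs it visits in order. The walk $W^+$ agrees with it up to the first marked hair and ends inside that hair. Any fixed set of hairs of total weight at least $3r$ is entirely unmarked with probability at most $e^{-3}$. So, with probability at least $1-e^{-3}$, the unmarked hairs visited by $W^+$ weigh less than $3r$. Adding the one marked hair and the one run, the edges with an abandoned shore then weigh at most $5r$.

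Apply the same construction with all arcs reversed, so that entries and exits trade roles. This gives a walk $W^-$ inside $B^-$ from some $w\in Z_0$ to $u$. Let $W$ consist of $W^-$, the arc $a$, and $W^+$. By tidiness, $W$ crosses a bipartition with an abandoned shore once in each direction, and every other bipartition at most once. The former contributes its weight to $\ex(W)$, and the latter contributes nothing. Hence $\ex(W)\le10r$ with probability at least $1-2e^{-3}>0.9$.

By Markov's inequality, this holds for at least half of $F'$ with probability at least $0.8$. The expected number of marked hairs is at most $Y/r$, so at most $2Y/r$ hairs are marked with probability at least $1/2$. Some outcome has both properties. It marks at most $6Y/r$ edges, and each of them contributes at most four vertices to $Z_0$.
\end{proof}

We now use the discount for shortcuts to make all other arcs on these walks short. Let $F_i$ be the set of arcs of class $i$ in $F$, and set $r_i:=\beta2^i/12$.

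\begin{lemma}\label{lem:short}
If $F_i\ne\emptyset$, then there is a set $Z\subseteq V$ with
\begin{equation}\label{eq:sizeZ}
|Z|\le\frac{24\Lambda}{r_i}+2\sum_{j\ge i+J}|F_j|
\end{equation}
such that at least half of the arcs $a\in F_i$ have the following property. The arc $a$ lies on a walk in $F$ with both ends in $Z$ and excess at most $10r_i$, in which every arc before or after $a$ has class less than $i$.
\end{lemma}

\begin{proof}
By \eqref{eq:prices} and \eqref{eq:cs}, each $a\in F_i$ has $d(a)\ge2^{i-1}\ge3r_i$. Apply Lemma~\ref{lem:hubs} to $F_i$ with $r=r_i$. Obtain $Z$ from $Z_0$ by adding both ends of every arc of $F$ of class at least $i+J$. This gives \eqref{eq:sizeZ}.

Let $a\in F_i$ lie on one of the walks from Lemma~\ref{lem:hubs}. Let $W$ be the maximal subwalk around $a$ without arcs of class at least $i+J$. Its ends lie in $Z$, and $\ex(W)\le10r_i$.

Suppose that an arc $a'$ of class at least $i$ occurs in $W$ before or after $a$. Choose it closest to $a$, and let $U$ be the subwalk whose first and last arcs are $a$ and $a'$, in some order. Let $m$ be the sum of $2^{\cl(b)}$ over the arcs $b$ of $U$, counted with multiplicity and omitting this occurrence of $a'$. Then $m\ge2^i$, and all arcs in this sum have class at most $i$. Start with $\ell(a')\ge2^i$ and add their lengths one at a time. By \eqref{eq:reward},
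\[
g(\ell(U))\le\sum_{b\in U}g(\ell(b))-\alpha m .
\]
The value of $d$ on the ends of $U$ is at most $g(\ell(U))$, because $d\le p\le g\circ\ell$ and $\ell$ satisfies the triangle inequality. On the other hand, $d=p$ on $F$ and $2^{\cl(a')}\le2^{J-1}m$. Therefore
\[
d(U)\ge\sum_{b\in U}g(\ell(b))-\beta s\,2^Jm=\sum_{b\in U}g(\ell(b))-\frac{\alpha m}{2}.
\]
It follows that $\ex(U)\ge\alpha2^{i-1}>10r_i$, a contradiction.
\end{proof}

\subsection{Predicting prices from hubs}

The restriction of $d$ to a small vertex set has a short approximate description.

\begin{definition}[Sketch]\label{def:sketch}
A \emph{sketch of size $N$ for class $i$} is a pair $(Z,D)$, where $Z\subseteq V$ has $N\ge1$ elements and
\[
D(w,w')=\sum_{S\in\mathcal{D}:\ w\notin S,\ w'\in S}y'_S\qquad\text{for }w,w'\in Z.
\]
Here $\mathcal{D}$ is a family of nonempty proper subsets of $Z$ that is cross-free on the ground set $Z$, and each $y'_S\in[0,2n^4]$ is an integer multiple of $r_i/(4n)$.
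\end{definition}

The tree representation of $\mathcal{D}$ has at most $2N$ edges, so $|\mathcal{D}|\le4N$. A sketch is specified by $Z$, this tree, the map from $Z$ to its nodes, and two numbers per edge. As $1/\beta\le n^3$, each number takes one of $O(n^8)$ values. Hence each class has at most $n^{C_0N}$ sketches of size $N$, for an absolute constant $C_0$. We set $C:=C_0+3$. Note that the set of sketches does not depend on $\sigma$.

Let $\pi_i(u,v)$ be the shortest-path distance from $u$ to $v$ with respect to $\max\{p,0\}$, using only arcs of $K$ of class less than $i$. It is $0$ if $u=v$ and $\infty$ if there is no such path. A sketch for class $i$ assigns to each arc $a=(u,v)$ of class $i$ the threshold
\[
\theta(a):=\max_{w,w'\in Z}\ \bigl(D(w,w')-\pi_i(w,u)-\pi_i(v,w')\bigr).
\]
The sketch is \emph{valid} if $p(a)\ge\theta(a)$ for all arcs $a$ of $K$ of class $i$. It \emph{predicts} such an arc if
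\[
\theta(a)\le p(a)<\theta(a)+\beta2^i .
\]

\begin{lemma}\label{lem:exists}
If $F_i\ne\emptyset$, then there is a valid sketch $(Z,D)$ for class $i$ that satisfies \eqref{eq:sizeZ} and predicts at least $|F_i|/2$ arcs.
\end{lemma}

\begin{proof}
Take $Z$ from Lemma~\ref{lem:short}. Intersect the members of $\mathcal{C}$ with $Z$, discard the results equal to $\emptyset$ or $Z$, and add up the $y$-values of equal sets. This gives a cross-free family on $Z$ with values at most $Y\le2n^4$. Round each value down to a multiple of $r_i/(4n)$. The resulting sketch satisfies $d-r_i\le D\le d$ on $Z\times Z$.

Let $a=(u,v)$ have class $i$. For all $w,w'\in Z$, the triangle inequality and $d\le p$ give
\[
D(w,w')\le d(w,w')\le\pi_i(w,u)+p(a)+\pi_i(v,w').
\]
So the sketch is valid. If $a$ lies on a $w$-$w'$ walk $W$ as in Lemma~\ref{lem:short}, then $d=p$ on $F$ yields
\[
D(w,w')\ge d(W)-11r_i\ge\pi_i(w,u)+p(a)+\pi_i(v,w')-11r_i .
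\]
Thus $p(a)\le\theta(a)+11r_i<\theta(a)+\beta2^i$, and the sketch predicts $a$.
\end{proof}

The next lemma concerns only the random prices, whether or not the algorithm aborts.

\begin{lemma}\label{lem:unlikely}
With probability at least $3/4$, the following holds for all $i$ and $N$. Every valid sketch of size $N$ for class $i$ predicts fewer than $CN\log n$ arcs.
\end{lemma}

\begin{proof}
Fix $i$ and a sketch of size $N$, and condition on $\sigma_a$ for all arcs of class less than $i$. This fixes $\pi_i$ and $\theta$. For an arc $a$ of class $i$, let $X_a:=0$ if $p(a)<\theta(a)$, let $X_a:=2$ if $a$ is predicted, and let $X_a:=1$ otherwise. These random variables are independent.

Increasing $\sigma_a$ by one decreases $p(a)$ by $\beta2^i$. So $a$ is predicted for at most one value $\tau$ of $\sigma_a$. If this value exists, then $X_a=0$ for all larger values, and $\Pr[\sigma_a=\tau]=\Pr[\sigma_a>\tau]$. Hence $\mathbb{E}[X_a]\le1$ in every case, and so $\mathbb{E}[\prod_aX_a]\le1$.

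If the sketch is valid and predicts at least $CN\log n$ arcs, then $\prod_aX_a\ge n^{CN}$. By Markov's inequality, this has probability at most $n^{-CN}$. A union bound over all classes and sketches gives a total of at most
\[
h\sum_{N\ge1}n^{C_0N}n^{-CN}\le\frac{2h}{n^3}\le\frac14.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:guarantee}]
With probability at least $1/2$, the algorithm does not abort and the conclusion of Lemma~\ref{lem:unlikely} holds. Assume both. By \eqref{eq:prices},
\[
\ell^Tx^*\le\frac{p^Tx^*}{1-\eps/2}\le(1+\eps)\Lambda .
\]
Lemmas~\ref{lem:exists} and~\ref{lem:unlikely} give, for every class $i$,
\[
|F_i|\le2C\log n\,\Bigl(\frac{288\Lambda}{\beta2^i}+2\sum_{j\ge i+J}|F_j|\Bigr).
\]
Multiply by $2^i$ and sum over $i$. For $M:=\sum_i2^i|F_i|$, we obtain
\[
M\le\frac{576\,Ch\log n}{\beta}\,\Lambda+\frac{8C\log n}{2^J}\,M .
\]
The last term is at most $M/2$ by the choice of $J$. As $h=O(\log n)$ and $1/\beta=O(\eps^{-1}\log^3n)$, we conclude that $\ell(F)\le2M=O(\eps^{-1}\log^5n)\cdot\Lambda$.
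\end{proof}

\section{Applications}\label{sec:applications}

We now return to an arbitrary strongly connected digraph $G$ with costs $c\ge0$.

\subsection{Implications for minimum-cost $k$-arc-connectivity}

\begin{proof}[Proof of Theorem~\ref{thm:light}]
It suffices to prove the statement with $1+3\eps$ in place of $1+\eps$. Let $\dist$ be the shortest-path distance in $G$ with respect to $c$. Every point of $Q_G$ supports a unit flow between any two vertices, so all distances are at most $L$.

Given $\bar x\in Q_K$, route the value of each arc along a fixed shortest path in $G$. This yields a point $x\in Q_G$ with
\begin{equation}\label{eq:back}
c^Tx=\dist^T\bar x,\qquad c(\supp x)\le\dist(\supp\bar x).
\end{equation}
Conversely, take an optimal point of $Q_G$, merge parallel arcs, and truncate all values at $1$. This gives a point $x^0\in Q_K$ with entries at most $1$ and $\dist^Tx^0\le L$. Moreover, $\dist(\supp x^0)\le n^2L$. Applying \eqref{eq:back} to $x^0$ therefore proves the theorem if $L=0$, if $\eps<n^{-2}$, or if $n$ is bounded by a constant.

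In the remaining case, set $\lambda:=\eps L/n^2$ and $\ell(a):=1+\dist(a)/\lambda$. These lengths satisfy the triangle inequality, and
\[
\Lambda\le\ell^Tx^0\le n^2+L/\lambda=(1+\eps)L/\lambda .
\]
Since $L/\lambda=n^2/\eps\le n^4$, condition \eqref{eq:range} holds. Repeat Algorithm~\ref{alg:main} until its output $x^*$ satisfies both bounds of Theorem~\ref{thm:guarantee}. Each run solves one linear program that can be separated by minimum cut computations, and the expected number of runs is at most $2$. Apply \eqref{eq:back} to $x^*$. As $\dist\le\lambda\ell$, we get
\[
c^Tx\le(1+\eps)\lambda\Lambda\le(1+3\eps)L,\qquad
c(\supp x)\le\lambda\,\ell(\supp x^*)=O(\eps^{-1}\log^5n)\cdot L.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $k\le\log^5n$, the solution of cost at most $2kL$ described in Section~\ref{sec:intro} suffices. Otherwise, choose a rational $\eps\le1$ within a factor of $2$ of $\sqrt{\log^5n/k}$, and take $x$ from Theorem~\ref{thm:light}. The vector $z:=\lceil kx\rceil$ is integral and $k$-arc-connected, and
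\[
c^Tz\le k\,c^Tx+c(\supp x)\le\Bigl(1+\eps+O\Bigl(\frac{\log^5n}{\eps k}\Bigr)\Bigr)kL=(1+O(\eps))\,kL.\qedhere
\]
\end{proof}

\subsection{Implications for cost-preserving rounding}

\begin{proof}[Proof of Corollary~\ref{cor:preserve}]
Let $\gamma$ be the constant hidden in Theorem~\ref{thm:main}. If $k'\le0$, the zero vector proves both statements. Otherwise, apply Theorem~\ref{thm:main} with requirement $k'$. Since $x/k\in Q_G$, its output satisfies
\[
c^Tz\le\Bigl(k'+\gamma\sqrt{k'\log^5n}\Bigr)L\le kL\le c^Tx .
\]

For the second statement, let $P$ be the set of vectors that dominate a convex combination of integral $k'$-arc-connected vectors. It is enough to use vectors with entries at most $k'$, so $P$ is a rational polyhedron. It is closed under increasing coordinates. If $x\notin P$, then some rational $c\ge0$ satisfies $c^Tx<c^Tz$ for all $z\in P$. This contradicts the first statement.
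\end{proof}

\end{document}
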